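# A short proof of Poisson statistics for continuum Anderson Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short elementary proof that the localized eigenvalues of a continuum Anderson Hamiltonian near the bottom of the spectrum are simple and have Poisson statistics. This was stated by Combes, Germinet and Klein, whose proof was later withdrawn. We allow any bounded periodic background and assume no continuity of the single-site density. A separate argument gives simplicity throughout the region of complete localization, and Poisson statistics at almost every energy in it.

## 1. Results

Let $\Lambda_L(x)=x+[-L/2,L/2)^d$. On $L^2(\mathbb R^d)$ consider
$$H_\omega=H_0+\sum_{j\in\mathbb Z^d}\omega_ju_j,\qquad H_0=-\Delta+V,\qquad u_j=u(\cdot-j).$$
We assume throughout:

- $V$ is real, bounded and $\mathbb Z^d$-periodic, and $\inf\operatorname{spec}H_0=0$.
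- $u_-\mathbf 1_{\Lambda_{\delta_-}(0)}\le u\le\mathbf 1_{\Lambda_{\delta_+}(0)}$, with $u_->0$ and $\delta_-\ge1$.
- The $\omega_j\in[0,M]$ are i.i.d., with a density satisfying $0<\rho_-\le\rho\le\rho_+$ on $[0,M]$.

Let $H^\Lambda$ be the operator on the torus $\Lambda=\Lambda_L(0)$, $L\in2\mathbb N$, and let $\Xi$ be the open region of complete localization, both as defined in [CGK]. The integrated density of states is $\mathcal N(E)=\lim|\Lambda|^{-1}\mathbb E\operatorname{tr}\mathbf 1_{(-\infty,E]}(H^\Lambda)$. We study two properties.

**(a) at an energy $E$.** If $n(E)=\mathcal N'(E)$ exists and is positive, the eigenvalues of $|\Lambda|(H^\Lambda-E)$ converge weakly, as $L\to\infty$, to the Poisson process of intensity $n(E)\,dx$.

**(b) on a set $I$.** Almost surely, every eigenvalue of $H_\omega$ in $I$ is simple.

### Previous results

For $\delta_-\ge2$, Theorem 2.1 of Combes, Germinet and Klein [CGK] asserts (a) and (b) on $\Xi\cap[0,E_0)$:

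- **(I)** for some $E_0>0$;
- **(II)** for any given $E_0$, under an explicit large-disorder condition.

The erratum [Err] states that this theorem is not proved, because of a mistake in the derivation of the Minami estimate.

The best previous result I know for $d\ge2$ is that of Dietlein and Elgart [DE], stated for $V=0$. Near the bottom of the spectrum they prove (b), and they prove (a) when $\rho$ is also Lipschitz. They construct configurations with well-spaced eigenvalues by induction, apply Cartan's lemma to a local discriminant, pass to a fixed energy through auxiliary deformed operators, and then use the limit argument of [CGK]. For $d=1$, Klopp [Kl1] proved a Minami-type estimate throughout the localized regime. The subject goes back to Molchanov [Mo] and Minami [Mi].

### What is new

Let $\phi>0$ be the periodic solution of $H_0\phi=0$. Put $E_*=\infty$ if $d=1$, and otherwise
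$$E_*=\frac{\pi^2u_-}{2\delta_+^2\lceil\delta_+\rceil^d}\Big(\frac{\min\phi}{\max\phi}\Big)^2 .$$

**Theorem 1.** Property (a) holds at every $E\in\Xi\cap(-\infty,E_*)$, and (b) holds on this set.

**Theorem 2.** Property (b) holds on all of $\Xi$, and (a) holds at Lebesgue-almost every $E\in\Xi$.

Theorem 1 proves (I) at full strength, with $E_0$ independent of $\rho$. It also proves (II) when $d=1$ or $E_0\le E_*$. Its whole proof is in Sections 2–4. The main step is that an isolated cluster of at least two eigenvalues at a given energy pins down two coupling constants. This replaces the inductive construction, Cartan's lemma and the deformed operators.

Theorem 2 concerns the rest of (II), for which I know of no earlier valid proof. It needs no condition on the disorder. It is proved in Sections 5–7, which are less elementary.

**What is not proved.** For $d\ge2$ and $E_0>E_*$, part (a) of (II) is obtained only outside a null set of energies in $[E_*,E_0)$, whereas [CGK] claims it at every point of differentiability. Everything else in their theorem is proved here. No lemma of [CGK] or [DE] is used.

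### Credit for ideas

Using the Neumann gap to exclude low-lying degeneracy is an idea of [DE], and averaging the spectral shift is an idea of [CGK]. Varying two couplings is in the spirit of the von Neumann–Wigner rule and of [Kl2]. Section 4 follows the schemes of [Mi] and [KM]. Sections 5–7 draw on [KT, Li] for the Bloch variety, on [KV] for its use in excluding decaying solutions, and on [NNS] for the reduction to Birman–Schwinger operators.

## 2. Preliminaries

Write $C_j=\Lambda_1(j)$ for the unit cells. For a cube $Q$ made of cells, $H^Q$ is the Dirichlet restriction of $H_\omega$ to $Q$. Constants $c,C$ may depend on the model and the energy, but not on volumes or small parameters. In this section they are uniform on bounded sets of energies.

We use three standard facts.

**Spectral averaging** [CH, Corollary 4.2]. If $A$ is self-adjoint, $W\ge0$ is bounded and $f\ge0$, then
$$\int\langle\sqrt W\varphi,f(A+tW)\sqrt W\varphi\rangle\rho(t)\,dt\le\rho_+\|f\|_1\|\varphi\|^2 .$$

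**(L1)** Each point of $\Xi$ has a neighbourhood $I$ such that, for $\operatorname{Re}z\in I$, $0<|\operatorname{Im}z|\le1$ and $R\ge1$,
$$\mathbb E\big\|\mathbf 1_{|x|>R}(H_\omega-z)^{-1}\mathbf 1_{\Lambda_{\delta_+}(0)}\big\|\le C|\operatorname{Im}z|^{-1}e^{-R^{1/4}} .$$

**(L2)** Almost surely, every eigenfunction with eigenvalue in $\Xi$ satisfies $\|\mathbf 1_{|x|>R}\psi\|=O(e^{-R^{1/4}})$ [GK2, Section 3].

Fact (L1) comes directly from the definition of $\Xi$. That definition gives scales $r_{k+1}\approx r_k^{3/2}$ at which two independent boxes are both singular with probability at most $e^{-\sqrt{r_k}}$. So one box is singular with probability at most $e^{-\sqrt{r_k}/2}$. Take the largest $r_k\le R$. If $\Lambda_{r_k}(0)$ is regular, the geometric resolvent inequality [GK1] bounds the norm by $Ce^{-cr_k}|\operatorname{Im}z|^{-1}$. Otherwise bound it by $|\operatorname{Im}z|^{-1}$.

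### Local traces

Let $\Pi_j$ be the finite-rank projection onto the Neumann eigenfunctions of $-\Delta$ on $C_j$ with eigenvalue at most $\kappa$. Let $H$ be $H_\omega$, or the operator on a torus or cube $D$. Since $u_j\ge u_-$ on $C_j$, spectral averaging in $\omega_j$ alone gives
$$\mathbb E_{\omega_j}|\operatorname{tr}\Pi_jf(H)|\le C_\kappa\|f\|_1. \tag{2.1}$$

A normalized eigenfunction of bounded energy has $\|\nabla\psi\|^2\le C$, so $\sum_j\|\Pi_j\psi\|^2\ge1-C/\kappa$. Hence, for $f\ge0$ supported in a fixed bounded interval,
$$(1-C/\kappa)\operatorname{tr}f(H^D)\le\sum_{j\in D}\operatorname{tr}\Pi_jf(H^D)\le\operatorname{tr}f(H^D). \tag{2.2}$$
Fixing a large $\kappa$ gives the Wegner estimate
$$\mathbb E\operatorname{tr}f(H^D)\le C|D|\,\|f\|_1. \tag{2.3}$$

### Good energies

Given $E$ and $Q$, put
$$P(\delta)=\mathbf 1_{[E-\delta,E+\delta]}(H^Q),\qquad N(\delta)=\operatorname{tr}P(\delta).$$
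Let $B_j$ be the event that $N(\varepsilon)\ge2$ after $\omega_j$ is replaced by *some* $t\in[0,M]$. This event does not depend on $\omega_j$. So (2.2) and (2.1) give
$$\mathbb E\big[N(\varepsilon);\,N(\varepsilon)\ge2\big]\le C\varepsilon|Q|\,\beta,\qquad \beta:=\frac1{|Q|}\sum_{j\in Q}\mathbb P(B_j). \tag{2.4}$$

From now on $R=\lceil|\log\varepsilon|^5\rceil$, and $Q$ has side $R^2$. Call $E$ **good** if $\beta=\beta(E,\varepsilon)\to0$ as $\varepsilon\to0$.

## 3. Every energy below $E_*$ is good

Fix $E<E_*$ and write $q=|Q|$. At most $Cq$ of the functions $u_j$ meet $Q$.

**Lemma 3.1.** If $\delta\le c/q$, every complex unit vector $\psi\in\operatorname{Ran}P(\delta)$ satisfies $|\int u_j\psi^2|\ge c/q$ for some $j$.

The integrand contains $\psi^2$, not $|\psi|^2$.

*Proof.* Let $w\ge0$ be supported in $\Lambda_{\delta_+}(j)$, and let $m$ be the $w$-weighted mean of a function $h$. Expand $h^2$ and $|h|^2$ about $m$, and apply Poincaré's inequality:
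$$\int w|h|^2-\Big|\int wh^2\Big|\le2\int w|h-m|^2\le2\|w\|_\infty\frac{\delta_+^2}{\pi^2}\int_{\Lambda_{\delta_+}(j)}|\nabla h|^2. \tag{3.1}$$

Suppose $d\ge2$. Extend $\psi$ by zero and write $\psi=\phi h$. Then $\int\phi^2|\nabla h|^2=\langle\psi,H_0\psi\rangle\le E+\delta$. Summing (3.1) over $j$ with $w=u_j\phi^2$ gives
$$\sum_j\Big|\int u_j\psi^2\Big|\ge u_-\Big(1-\frac{E+\delta}{E_*}\Big),$$
which proves the claim.

Suppose $d=1$, and let $g=(H^Q-E)\psi$, so that $\|g\|\le\delta$. The flux $\operatorname{Im}(\bar\psi\psi')$ vanishes at the ends of $Q$ and has derivative $-\operatorname{Im}(\bar\psi g)$. It is therefore bounded by $\delta$.

Choose $j$ with $\int_{C_j}|\psi|^2\ge1/q$. After multiplying $\psi$ by a phase, $\psi(x_0)\ge q^{-1/2}$ at some $x_0\in C_j$. Then $y=\operatorname{Im}\psi$ has $y(x_0)=0$ and $|y'(x_0)|\le\delta\sqrt q$. Gronwall's inequality gives $|y|\le C\delta\sqrt q$ on $Q\cap\operatorname{supp}u_j$. Hence
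$$\operatorname{Re}\int u_j\psi^2=\int u_j(|\psi|^2-2y^2)\ge u_-/q-C\delta^2q\ge c/q.\qquad\square$$

**Lemma 3.2.** For $0<\delta<g\le1$,
$$\mathbb P\{2\le N(\delta)=N(g)\}\le Cq^{10}(\delta/g)^2 .$$

*Proof.* Let $\gamma=cq^{-2}$ with $c$ small. We may assume $\delta\le\gamma g/4$, since otherwise the bound is trivial.

On the event in question, put $P=P(\delta)$. Since $\sum_k u_k\ge u_-$, some $k$ has $\|Pu_kP\|\ge c/q$. A quadratic form on a complex space of dimension at least two has a nontrivial zero. So some unit vector $\psi\in\operatorname{Ran}P$ has $\int u_k\psi^2=0$. Lemma 3.1 gives $j\ne k$ with $|\int u_j\psi^2|\ge c/q$.

Let $W=su_j+tu_k$. As $\bar\psi\in\operatorname{Ran}P$, we have $\|PWP\|\ge|\int W\psi^2|\ge c|s|/q$. Also $\|PWP\|\ge c|t|/q-|s|$. Together these give
$$\|P(su_j+tu_k)P\|\ge\gamma(|s|+|t|)\qquad(s,t\in\mathbb R). \tag{3.2}$$

Now fix $j,k$ and all the other couplings. Let $Z\subset[0,M]^2$ be the set of $(\omega_j,\omega_k)$ for which the event and (3.2) hold. Take two points of $Z$ at $\ell^1$-distance $a\le\gamma g/4$. Call their operators $H$ and $H'=H+W$, and their projections $P$ and $P'$. Then $\|W\|\le a$, and
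$$\|P'WP\|=\|P'(H'-E)P-P'(H-E)P\|\le2\delta,$$
$$\|(1-P')P\|\le\|(H'-E)P\|/g\le(\delta+a)/g\le\gamma/2 .$$
Thus $\gamma a\le\|PWP\|\le2\delta+\gamma a/2$, so $a\le4\delta/\gamma$.

Cut $[0,M]^2$ into at most $C(\gamma g)^{-2}$ squares of $\ell^1$-diameter at most $\gamma g/4$. Each meets $Z$ in a set of area at most $C(\delta/\gamma)^2$. So $Z$ has probability at most $Cq^8(\delta/g)^2$. Sum over the $Cq^2$ pairs $(j,k)$. $\square$

**Proposition 3.3.** Every $E<E_*$ is good.

*Proof.* Fix $r\in\mathbb N$, put $\delta_i=\varepsilon^{3^{-i}}$ for $0\le i\le r$, and let $\varepsilon$ be small. Write $N_s,P_s$ for $N,P$ with $\omega_j$ replaced by $s$. On $B_j$ there is a $t$ with $N_t(\varepsilon)\ge2$, and one of two cases occurs.

*Case 1: $N_t(\delta_i)=N_t(\delta_{i+1})$ for some $i<r$.* Eigenvalues are 1-Lipschitz in the coupling. So $2\le N_s(2\delta_i)=N_s(\delta_{i+1}/2)$ whenever $|s-t|\le\delta_i$. These values of $s$ have probability at least $\rho_-\delta_i$. By Fubini and Lemma 3.2, this case has, for each $i$, probability at most
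$$Cq^{10}\delta_i/\delta_{i+1}^2=Cq^{10}\delta_{i+1}.$$

*Case 2: $N_t(\delta_r)\ge r$.* By (2.3), outside an event of probability $Cq\delta_r$ the actual configuration has $N(2\delta_r)=0$. As the coupling moves from $t$ to $\omega_j$, at least $r$ eigenvalues must then each travel a distance $\delta_r$ inside $[E-2\delta_r,E+2\delta_r]$. The Hellmann–Feynman formula gives
$$r\delta_r\le\int_0^M\operatorname{tr}\big(u_jP_s(2\delta_r)\big)\,ds .$$
The right side has expectation at most $\rho_-^{-1}\mathbb E\operatorname{tr}(u_jP(2\delta_r))$. By (2.3), the sum of these expectations over $j$ is at most $Cq\delta_r$.

Using Markov's inequality in Case 2 and adding the cases, we get
$$\beta\le C/r+Crq^{10}\varepsilon^{3^{-r}} .$$
Since $q$ is polylogarithmic in $1/\varepsilon$, it remains to let $\varepsilon\to0$ and then $r\to\infty$. $\square$

## 4. From good energies to (a) and (b)

Call $j$ *interior* for a torus or cube $D$ if $H^D$ coincides with $H_\omega$ on $\{|x-j|\le2R\}$. If $D$ has side at least $R^2$, all but a fraction $O(1/R)$ of its sites are interior. Let $\theta$ be a smooth cutoff, with uniformly bounded derivatives, equal to 1 on $\{|x-j|\le R+1\}$ and to 0 outside $\{|x-j|\le R+2\}$.

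Fix $E\in\Xi$ and $w\notin\mathbb R$. Put $z=E+\varepsilon w$ and $\chi=\mathbf 1_{\Lambda_{\delta_+}(j)}$. For interior $j$,
$$(H^D-z)\theta(H_\omega-z)^{-1}\chi=\chi+[-\Delta,\theta](H_\omega-z)^{-1}\chi .$$
The interior gradient estimate and (L1) therefore give
$$\mathbb E\big\|\chi\big((H^D-z)^{-1}-(H_\omega-z)^{-1}\big)\chi\big\|\le C_w\varepsilon^{-2}e^{-R^{1/4}}\to0. \tag{4.1}$$

Write $F_\varepsilon(x)=F((x-E)/\varepsilon)$. For $F\in C_c(\mathbb R)$ and fixed $\kappa$, it follows that
$$\mathbb E|\operatorname{tr}\Pi_j(F_\varepsilon(H^D)-F_\varepsilon(H_\omega))|=o(\varepsilon),$$
uniformly in $D$ and interior $j$. Indeed, (4.1) gives this for $F(x)=\operatorname{Im}(x-w)^{-1}$. These functions span a dense subspace of $L^1$, and (2.1) controls the approximation.

Now take $F\ge0$ and put $X_j=\operatorname{tr}\Pi_jF_\varepsilon(H_\omega)$. Use (2.2) and (2.3), and use (2.1) at the non-interior sites. This gives
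$$\mathbb E\Big|\operatorname{tr}F_\varepsilon(H^D)-\sum_{j\in D}X_j\Big|\le\varepsilon|D|\big(C/\kappa+o(1)\big). \tag{4.2}$$
For fixed $\kappa$, the $o(1)$ is uniform over all $D$ of side at least $R^2$.

**Proposition 4.1.** Property (a) holds at every good $E\in\Xi$.

*Proof.* Let $f\ge0$ be continuous and supported in $[-a,a]$. Put $\varepsilon=a/|\Lambda|$ and $f_L(x)=f(|\Lambda|(x-E))$, so that $f_L=F_\varepsilon$ with $F=f(a\,\cdot)$. Fill a fraction $1-o(1)$ of $\Lambda$ with lattice translates $Q_m$ of $Q$ at mutual distance greater than $\delta_+$. The variables $Y_m(f)=\operatorname{tr}f_L(H^{Q_m})$ are i.i.d.

Apply (4.2) to $\Lambda$ and to each $Q_m$. Letting $L\to\infty$ and then $\kappa\to\infty$ gives
$$\mathbb E\Big|\operatorname{tr}f_L(H^\Lambda)-\sum_mY_m(f)\Big|\to0 .$$
Next let $D$ in (4.2) be a torus whose side tends to infinity, with $L$ fixed. This gives $|\mathbb EX_0-\int f_L\,d\mathcal N|\le\varepsilon(C/\kappa+o(1))$. Since $\mathcal N$ is differentiable at $E$, we conclude that
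$$\sum_m\mathbb EY_m(f)=|\Lambda|\int f_L\,d\mathcal N+o(1)\to n(E)\int f .$$

Let $N_m$ be $N(\varepsilon)$ for the cube $Q_m$. The quantities $1-e^{-Y_m(f)}$ and $Y_m(1-e^{-f})$ agree if $N_m\le1$, and always differ by at most $N_m$. By (2.4), their expected differences sum to $O(\beta)=o(1)$. Hence
$$\sum_m\mathbb E\big(1-e^{-Y_m(f)}\big)\to n(E)\int(1-e^{-f}).$$
The summands are equal and their number tends to infinity. By independence,
$$\mathbb E\,e^{-\operatorname{tr}f_L(H^\Lambda)}\to\exp\Big(-n(E)\int(1-e^{-f})\Big).$$
This is the Laplace functional of the Poisson process. $\square$

**Proposition 4.2.** If almost every point of a bounded open interval $I\subset\Xi$ is good, then (b) holds on $I$.

*Proof.* Let $T^Q$ be the spectral projection of $H^Q$ onto those eigenvalues in $I$ that have another eigenvalue within $\varepsilon/2$, counting multiplicity. By (2.4) and dominated convergence,
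$$\mathbb E\operatorname{tr}T^Q\le\frac2\varepsilon\int_I\mathbb E[N(\varepsilon);N(\varepsilon)\ge2]\,dE=o(|Q|).$$
Let $Z_\varepsilon$ be the minimum of $\operatorname{tr}(\mathbf 1_{C_0}T^Q)$ over the translates of $Q$ for which $0$ is interior. By stationarity, $\mathbb EZ_\varepsilon\to0$. By Fatou's lemma, $\liminf_nZ_{1/n}=0$ almost surely.

Suppose $\psi_1,\psi_2$ are orthonormal eigenfunctions of $H_\omega$ with the same eigenvalue $e\in I$. By (L2), $\|(H^Q-e)\theta\psi_i\|=o(\varepsilon)$ for all these translates. So the projection $P=\mathbf 1_{[e-\varepsilon/4,e+\varepsilon/4]}(H^Q)$ satisfies $P\theta\psi_i\to\psi_i$. For small $\varepsilon$ it has rank at least two, and so $P\le T^Q$.

It follows that $\|\mathbf 1_{C_0}\psi_1\|^2\le\liminf_n Z_{1/n}=0$. By stationarity the same holds for every cell, which is impossible. $\square$

Propositions 3.3, 4.1 and 4.2 prove **Theorem 1**.

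## 5. The Bloch variety over the slit plane

For Theorem 2 we must show that almost every $E\in\Xi$ is good. We do this by continuing a degeneracy analytically to negative energies and excluding it there by Floquet theory.

A *hypersurface* is a closed complex analytic set of pure codimension one. We use the following standard facts [Ch].

- A hypersurface contained in another is a union of irreducible components of the larger one. In particular, it contains every path of regular points of the larger one that it meets.
- The regular part of an irreducible set remains connected after a proper analytic subset is removed.
- If $y_i(x)$ are the roots of a monic polynomial with holomorphic coefficients and $g$ is harmonic, then $\max_ig(y_i(x))$ is continuous and plurisubharmonic.

The next lemma is a classical argument of Hartogs.

**Lemma 5.1.** Let $D\subset\mathbb C^n$ be a domain and $Y\subset D\times\mathbb C$ a hypersurface. Suppose some fibre $Y_x$ is neither empty nor $\mathbb C$. Then $Y$ has points above every nonempty open piece of $D\cap(a+\mathbb R^n)$, for every $a\in\mathbb C^n$.

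*Proof.* Remove from $D$ the proper analytic set where $Y_x=\mathbb C$. The remaining set is connected, and the fibres over it are discrete. On a small ball, choose $b$ lying in none of the fibres, and put $p(x)=\max_{y\in Y_x}\log|y-b|^{-1}$, with $\max\emptyset=-\infty$.

By Weierstrass preparation, $p$ is continuous into $[-\infty,\infty)$ and plurisubharmonic where finite, hence plurisubharmonic. If $p=-\infty$ on an open piece of $a+\mathbb R^n$, then $p\equiv-\infty$ on the ball. Chains of balls would then show that all fibres are empty. $\square$

Let $H_0(k)=(-i\nabla+k)^2+V$ on $\mathbb R^d/\mathbb Z^d$, let $\Omega=\mathbb C\setminus[0,\infty)$, and set
$$\mathcal B=\{(k,z)\in\mathbb C^d\times\Omega:z\in\operatorname{spec}H_0(k)\}.$$
This hypersurface is invariant under $k\mapsto-k$ and is *periodic*, meaning invariant under $k\mapsto k+m$ for $m\in2\pi\mathbb Z^d$.

The free operator is diagonal with entries $(k+m)^2$, so $\operatorname{spec}H_0(k)$ lies within $\|V\|_\infty$ of these numbers. Their imaginary parts give Thomas's bound: for $k=(\pm\pi+ib,k')$ with $k'$ real, and fixed $z$,
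$$\|(H_0(k)-z)^{-1}\|=O(1/|b|)\qquad(|b|\to\infty). \tag{5.1}$$

For $\eta\in\mathbb R^d$, the eigenvalue $\lambda(\eta)$ of $H_0(i\eta)$ with least real part is real and algebraically simple, with a positive eigenfunction. The function $\lambda$ is analytic, even and concave, and $\lambda(\eta)<\lambda(0)=0$ for $\eta\ne0$; see [Ag, Ku]. Call the points $(i\eta,\lambda(\eta))$, $\eta\ne0$, *principal*. They are regular points of $\mathcal B$.

Liu [Li] proved that the full Bloch variety is irreducible modulo periodicity when $V$ is continuous. We need a version for bounded $V$ and over $\Omega$.

**Proposition 5.2.** For $d\ge1$, every nonempty periodic hypersurface $Y\subset\mathcal B$ contains a principal point.

*Proof.* We use induction on $d$. Write $k=(\zeta,k')$, $\zeta=a+ib$ and $z=\zeta^2+w$. Let $\bar V$ be the mean of $V$ in $x_1$, and put $\bar H(k')=(-i\nabla'+k')^2+\bar V$. For $d=1$ this is just the number $\bar V$.

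The free part of $H_0(k)-\zeta^2$ has entries $2\zeta m_1+m_1^2+(k'+m')^2$. This has two consequences.

(i) For real $k'$ and large $b$, each eigenvalue $w$ satisfies either $|\operatorname{Im}w|\ge4\pi b-\|V\|_\infty$ or $|\operatorname{Im}w|\le\|V\|_\infty$. Call the latter *central*. A unit eigenfunction for a central $w$ differs from its $x_1$-mean $v_0$ by $O(1/b)$. Hence $(\bar H(k')-w)v_0=O(1/b)$. As $\bar H(k')$ is self-adjoint, $|\operatorname{Im}w|\le C/b$, uniformly over central eigenvalues.

(ii) Let $b\to\infty$ with $0\le a\le2b$, and let $k'$ stay in a compact subset of $\mathbb C^{d-1}$. The entries with $m_1\ne0$ tend to infinity uniformly. Indeed, if the imaginary part has modulus below $b|m_1|$, then $|m'|\ge cb|m_1|$ and the real part exceeds $cb^2$. So the resolvent converges in norm to that of $\bar H(k')$, extended by zero. Eigenvalues in bounded sets therefore converge with their algebraic multiplicities.

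*Step 1: a first central eigenvalue in $Y$.* Since $\mathcal B$ has no points with $k$ real, $Y$ is not invariant under all translations in $k$. After relabelling coordinates, Lemma 5.1 applies with fibre variable $\zeta$. For large $T$ it gives a point of $Y$ with $k'$ real, $|\operatorname{Re}z|<1$ and $\operatorname{Im}z=T$.

By periodicity we may assume that $w$ is within $\|V\|_\infty$ of $[0,\infty)$. Then $2ab\ge T-C$ and $a^2-b^2\le C$. Replacing $Y$ by its reflection under $k\mapsto-k$ if necessary, we get
$$\zeta\in\mathcal D:=\{b>A,\ ab>A\},$$
where $A$ is a fixed large constant.

Keep this $k'$. For $\zeta\in\mathcal D$, every central $w$ has $\zeta^2+w\in\Omega$. Let $Y(\zeta)$ be the set of central $w$ with $(\zeta,k',\zeta^2+w)\in Y$. These sets are the fibres of a hypersurface in $\mathcal D\times\mathbb C$. By Lemma 5.1, $Y(\zeta_0)\ne\emptyset$ for some $\zeta_0$ with $4A\le b_0\le a_0\le2b_0$.

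*Step 2: a bounded sequence.* Put $m(\zeta)=\min\operatorname{Re}Y(\zeta)$, with $\min\emptyset=\infty$. By (i), we can choose $\alpha=cb_0$ so that $|\alpha\operatorname{Im}w|\le1$ on the disc $|\zeta-\zeta_0|\le b_0/2$. On this disc
$$\nu(\zeta)=\min_{w\in Y(\zeta)}\operatorname{Re}e^{\alpha w}$$
is superharmonic, and $\frac12e^{\alpha m}\le\nu\le e^{\alpha m}$.

By positivity and the mean value inequality, some $\zeta_1=\zeta_0+\frac12b_0e^{i\vartheta}$ with $\pi/6\le\vartheta\le\pi/4$ has $\nu(\zeta_1)\le24\nu(\zeta_0)$. Thus
$$m(\zeta_1)\le m(\zeta_0)+C/b_0,\qquad b_1\ge\tfrac54b_0,\qquad b_1\le a_1\le2b_1 .$$
Iterating gives points $\zeta_n$ with $b_n\to\infty$ and $m(\zeta_n)$ bounded.

*Step 3: the limit.* Let $k'$ vary again, and put $Y_n=\{(k',w):(\zeta_n,k',\zeta_n^2+w)\in Y\}$. By (ii), near any point and for large $n$, $Y_n$ is the zero set of a monic polynomial in $w$ with bounded degree and bounded holomorphic coefficients. By Montel's theorem, a subsequence converges to a periodic hypersurface $Y_\infty$ in the full Bloch variety of $\bar H$. Step 2 shows that $Y_\infty\ne\emptyset$.

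Let $\mu$ be the lowest eigenvalue of $\bar H(0)$. We claim that $(0,\mu)\in Y_\infty$. This is trivial if $d=1$. If $d\ge2$, then (5.1) shows that $w$ is not constant on any component of $Y_\infty$, so it takes nonreal values. By induction, $Y_\infty$ contains a principal point for $\bar V-\mu$, shifted by $\mu$. It therefore contains the whole ray of such points, and their limit $(0,\mu)$.

*Step 4: conclusion.* By (ii), for large $b$ and $0\le a\le2b$ the operator $H_0(\zeta,0)-\zeta^2$ has exactly one eigenvalue $w(\zeta)$ near $\mu$, and it is simple. By Step 3, the corresponding point lies in $Y$ when $\zeta=\zeta_n$, for large $n$ in the subsequence.

Decrease $a$ to 0 with $b=b_n$ fixed. Then $\zeta^2+w(\zeta)$ stays in $\Omega$, so the point stays in $Y$. Finally, $\lambda(be_1)+b^2$ lies between $-\|V\|_\infty$ and $\operatorname{Re}w(ib)$, so by (ii) it equals $w(ib)$. The endpoint is thus principal. $\square$

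From now on $d\ge2$, since Theorem 1 covers $d=1$. The principal points then form a connected set. So every irreducible component of $\mathcal B$ is a translate of the one containing them.

## 6. Simplicity below the spectrum

**Lemma 6.1.** Let $\lambda(\eta)=z<0$ and $\psi\in H^2(\mathbb R^d)$. Suppose that $f=(H_0-z)\psi$ has compact support and that $\int u_j\psi^2=0$ for all $j$. Then $e^{\eta\cdot x+\tau|x|}\psi\in L^2$ for some $\tau>0$.

*Proof.* Let $\phi_\xi>0$ solve $H_0\phi_\xi=\lambda(\xi)\phi_\xi$, with $e^{\xi\cdot x}\phi_\xi$ periodic. Suppose that $\xi$ lies on the segment $[0,\eta]$ and that $h=\psi/\phi_\xi$ is in $L^2$, hence in $H^1$. Put $g=\min(e^{2\tau|x|},n)$ with $\tau\le1$. Inequality (3.1), with $w=e^{2\xi\cdot j}u_j\phi_\xi^2$, gives $\int g|h|^2\le C\int g|\nabla h|^2$.

Both $p=\phi_\xi\phi_{-\xi}>0$ and $J=\phi_\xi\nabla\phi_{-\xi}-\phi_{-\xi}\nabla\phi_\xi$ are continuous and periodic, and $\operatorname{div}J=0$. Multiply the equation for $\psi$ by $g\phi_{-\xi}\bar h$ and integrate by parts:
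$$\int gp\big(|\nabla h|^2+(\lambda(\xi)-z)|h|^2\big)=\operatorname{Re}\int g\phi_{-\xi}f\bar h+\operatorname{Re}\int\big(\tfrac12|h|^2J-p\bar h\nabla h\big)\cdot\nabla g .$$
Here $\lambda(\xi)\ge z$ and $|\nabla g|\le2\tau g$. For small $\tau$, independent of $\xi$ and $n$, the last term can be absorbed on the left. Letting $n\to\infty$ gives $e^{\tau|x|}h\in L^2$. Starting from $\xi=0$, finitely many such steps reach $\xi=\eta$. $\square$

For $z\in\Omega$ define the compact operator $K_\omega(z)=\sqrt u(H_\omega-z)^{-1}\sqrt u$ and the analytic curve
$$\Sigma_\omega=\{(z,s)\in\Omega\times\mathbb C:1-sK_\omega(z)\text{ is not invertible}\}.$$
For an irreducible component $S$, let $S^\circ$ be the set of its points at which $\Sigma_\omega$ is locally a graph over $z$. This set is connected, and its complement in $S$ is discrete. The Riesz projection $\Theta(\sigma)$ of $K_\omega(z)$ at $1/s$ is holomorphic in $\sigma=(z,s)\in S^\circ$, so its rank is constant.

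If $z<0$, then $K_\omega(z)$ is self-adjoint and $s$ is real. By the Birman–Schwinger principle, the rank of $\Theta$ is then the multiplicity of $z$ as an eigenvalue of $H_\omega-su$.

**Proposition 6.2.** For each real $t$, the negative eigenvalues of $H_\omega-tu$ are almost surely simple.

*Proof.* Suppose not.

*Step 1: a degeneracy that does not split.* The negative eigenvalues are discrete. They depend continuously on $\omega$ in the product topology, because $K_\omega(z)$ does so in norm. By a countable covering there are a cylinder set $\mathcal O$, which is a product of intervals, and an interval $[a,b]\subset(-\infty,0)$ with the following properties. On $\mathcal O$, neither $a$ nor $b$ is an eigenvalue, and the discriminant of the eigenvalues in $[a,b]$ vanishes with positive probability.

This discriminant is analytic in any finite set of couplings. By Fubini, it vanishes identically on some slice of $\mathcal O$ in which those couplings vary. Such slices approximate every point of $\mathcal O$, so the discriminant vanishes on all of $\mathcal O$.

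The number of distinct eigenvalues in $[a,b]$ is maximal on an open subset of $\mathcal O$. Fix a finitely supported $\omega$ in this subset. Near $\omega$ there is a multiple eigenvalue that does not split. By first-order perturbation theory, its projection satisfies
$$Pu_jP=c_jP\qquad\text{for all }j. \tag{6.1}$$
Here $c_0>0$, because $H_\omega\ge0$. Varying the coupling at $0$ therefore gives a real arc of $\Sigma_\omega$ on which (6.1) holds. Let $S^\circ$ contain a subarc. Then $\operatorname{rank}\Theta\ge2$ on $S^\circ$.

*Step 2: vanishing at principal points.* Put $\Psi(\sigma)=(H_\omega-z)^{-1}\sqrt u\,\Theta(\sigma)$. By (6.1), the bilinear forms $b_j(v,v')=\int u_j(\Psi v)(\Psi v')$ are pairwise linearly dependent on the arc. This is an analytic condition, so it holds on all of $S^\circ$.

At any $\sigma\in S^\circ$ with $z<0$, the form $b_0(v,v')=s^{-2}\int vv'$ is nondegenerate on $\operatorname{Ran}\Theta$. Its isotropic vectors therefore span $\operatorname{Ran}\Theta$. For each of them, $\Psi v$ satisfies the hypotheses of Lemma 6.1. So the conclusion of that lemma holds on all of $\operatorname{Ran}\Psi(\sigma)$.

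Fix $\sigma_0$ on the arc and $v$ with $\psi:=\Psi(\sigma_0)v\ne0$. The functions $f_\sigma=(H_0-z)\Psi(\sigma)v$ are supported in a fixed compact set. Their Floquet transforms
$$\hat f_\sigma(k)(x)=\sum_{n\in\mathbb Z^d}f_\sigma(x+n)e^{-ik\cdot(x+n)}$$
are holomorphic on $S^\circ\times\mathbb C^d$.

Let $\mathcal B^\circ\subset\mathcal B$ be the set where $z$ is an algebraically simple eigenvalue with $\nabla_kz\ne0$, and let $\pi(k,z)$ be its Riesz projection. Call $(k,z)\in\mathcal B^\circ$ *null* if $\pi(k,z)\hat f_\sigma(k)=0$ for every $\sigma\in S^\circ$ above $z$.

Principal points are null. Indeed, Lemma 6.1 makes the Floquet transform of $\Psi(\sigma)v$ converge there, so $\hat f_\sigma(k)\in\operatorname{Ran}(H_0(k)-z)$.

*Step 3: every point of $\mathcal B^\circ$ is null.* Take a polydisc chart $U_1\times U'$ of $\mathcal B^\circ$ whose first coordinate is $z$. Suppose an open piece of a translate of $\mathbb R^d$ in this chart consists of null points. By Lemma 5.1, each connected component of the part of $S^\circ$ above $U_1$ contains an arc above the $z$-range of that piece. The identity theorem, applied to $\pi\hat f_\sigma$ on each such component times $U'$, shows that the whole chart is null.

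Near a principal point, take as coordinates $z$ and $d-1$ of the numbers $-ik_l$. The real points of this chart are principal, so the chart is null. Being null is invariant under $2\pi\mathbb Z^d$. Proposition 5.2 and chains of charts now show that all of $\mathcal B^\circ$ is null.

Proposition 5.2 also shows that $\mathcal B\setminus\mathcal B^\circ$ has codimension at least two in $\mathbb C^d\times\Omega$. The function $(H_0(k)-z)^{-1}\hat f_\sigma(k)$ has no pole along $\mathcal B^\circ$, so it extends holomorphically to $S^\circ\times\mathbb C^d$. In particular, $\hat\psi(k)$ is entire.

*Step 4: contradiction.* Fix a real $k'$ and $\varphi\in L^2(C_0)$. The function
$$g(k_1)=\int_{C_0}\bar\varphi\,e^{ik\cdot x}\hat\psi(k)\,dx$$
is entire and $2\pi$-periodic. We have $H_0(k)-z=(1+A(k_1))(H_0(0,k')-z)$, where $A$ is a polynomial with values in the Schatten class of order $p=d+1$. Both $\det_p(1+A)$ and $\det_p(1+A)(1+A)^{-1}$ are bounded by $C\exp(C\|A\|_p^p)$ [DS, §XI.9]. So $g$ is an entire quotient of functions of finite order, and has finite order itself.

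By (5.1), $|g|\le Ce^{r|\operatorname{Im}k_1|}$ on the lines $\operatorname{Re}k_1=\pm\pi$, where $r$ depends only on $\operatorname{supp}f_{\sigma_0}$. Phragmén–Lindelöf extends this bound to the strip between them. Thus $g$ is a trigonometric polynomial of degree at most $r$.

Since $k'$ and $\varphi$ were arbitrary, $\psi$ vanishes for $|x_1|>r+1$. But $\psi$ is an eigenfunction of a Schrödinger operator with bounded potential. Unique continuation gives $\psi=0$, a contradiction. $\square$

## 7. Proof of Theorem 2

If $H$ is self-adjoint and $G$ is Hilbert–Schmidt, then $G(H-z)^{-1}G^*$ has nontangential norm limits at almost every real point [Ya, §6.1]. Apply this with $G=\sqrt u\,\mathbf 1_I(H_\omega)$ for bounded open intervals $I$. The remaining part of $K_\omega$ is analytic across $I$. So $K_\omega(E+i0)$ exists for almost every $E$.

**Lemma 7.1.** For almost every $(\omega,E)$, the nonzero eigenvalues of $K_\omega(E+i0)$ are simple.

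*Proof.* Fix $\omega$ for which Proposition 6.2 holds for all rational $t$, and suppose the claim fails on a set of energies of positive measure. By countability there are a compact set $A$ of positive measure, a height $h>\operatorname{diam}A$, and a circle $\Gamma$ with $0$ in its exterior, such that:

- for $E\in A$, the operator $K_\omega(E+i0)$ has a multiple eigenvalue inside $\Gamma$ and no spectrum on $\Gamma$;
- $K_\omega(z)$ has no spectrum on $\Gamma$ for $z$ in the Lipschitz domain $\{x+iy:\operatorname{dist}(x,A)<y<h\}$.

The discriminant of the eigenvalues inside $\Gamma$ is bounded and holomorphic on this domain, with nontangential limit zero on $A$. By the Luzin–Privalov uniqueness theorem it vanishes identically. So $\Sigma_\omega$ has a component on which $\operatorname{rank}\Theta\ge2$.

By Lemma 5.1, this component contains an arc above the negative real axis. Along the arc $s$ is real. It is not constant, because the negative spectrum of $H_\omega-su$ is discrete. So $s$ takes a rational value, contrary to the choice of $\omega$. $\square$

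By Fubini, for almost every $E\in\Xi$ the conclusion of Lemma 7.1 holds almost surely. We show that every such $E$ is good.

For a compact operator $K$ put
$$\Phi(K)=\inf\{\|(1+\tau K)|_X\|:\ \tau\in[-M,M],\ \dim X=2\}.$$
This is Lipschitz in $K$. By compactness, $\Phi(K)=0$ forces some $1+\tau K$ to have a kernel of dimension at least two. So $\Phi(K_\omega(E+i\varepsilon))$ converges almost surely to a positive limit.

Let $z=E+i\varepsilon$ and $G=(H^Q-z)^{-1}$. By (2.3), $\|G\|\le\varepsilon^{-1/4}$ with probability $1-o(1)$. Suppose that this holds and that $B_j$ occurs. Then, for some $\tau\in[-M,M]$, we have $\|(H^Q+\tau u_j-z)\psi\|\le2\varepsilon\|\psi\|$ on a two-dimensional space. On that space,
$$\|\psi+\tau Gu_j\psi\|\le2\varepsilon^{3/4}\|\psi\|,\qquad\text{and hence}\qquad\|\psi\|\le2M\varepsilon^{-1/4}\|\sqrt{u_j}\psi\| .$$
Therefore $\Phi(\sqrt{u_j}G\sqrt{u_j})\le4M\varepsilon^{1/2}$.

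By (4.1) and stationarity, uniformly over interior $j$,
$$\mathbb P(B_j)\le\mathbb P\{\Phi(K_\omega(E+i\varepsilon))\le o(1)\}+o(1)\to0 .$$
The other sites form a vanishing fraction of $Q$, so $E$ is good. Propositions 4.1 and 4.2 now give **Theorem 2**. $\square$
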